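\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\ffi{\varphi}
\def\eps{\varepsilon}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\Z{{\mathbb{Z}}}
\def\E{{\mathbb{E}}}
\def\P{{\mathbb{P}}}
\def\D{{\mathcal{D}}}
\def\F{{\mathcal{F}}}
\def\Nm{{\mathrm{N}}}
\def\hgt{{\mathrm{ht}}}
\def\re{{\mathrm{Re}\,}}
\def\fa{{\mathfrak{a}}}
\def\fb{{\mathfrak{b}}}
\def\fc{{\mathfrak{c}}}
\def\fd{{\mathfrak{d}}}
\def\fp{{\mathfrak{p}}}
\newcommand{\norm}[1]{{\|{#1}\|}}

\newenvironment{notation}{\vskip3pt\noindent\textit{Notation}\,:\ }{\vskip3pt}
\newenvironment{remark}{\vskip3pt\noindent\textit{Remark}\,:\ }{\vskip3pt}

\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

\title[Reconstruction from the $2$-deck]{Reconstruction of almost all subsets of a cyclic group from their autocorrelation}
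\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The {\em $2$-deck} of a set $E\subset\Z/n\Z$ is the multiset of its differences. It carries the same information as the modulus of the Fourier transform of $\chi_E$. We prove the conjecture of Radcliffe and Scott that almost every set is determined by its $2$-deck, up to translation and reflection. The proportion of exceptions is $O(2^{-\sqrt n/3})$ for odd $n$ and is asymptotic to $\sqrt{2/(\pi n)}$ for even $n$. We also show that no $2$-deck is shared by more than $e^{o(n)}$ sets. The proofs combine the geometry of ideal lattices in cyclotomic fields with entropy estimates.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with a uniqueness question that has been asked both by crystallographers and by combinatorialists. The {\it $2$-deck}, or {\it autocorrelation}, of a set $E\subset\Z/n\Z$ is the function
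$$
N_E(x)=|E\cap(E-x)|.
$$
Its Fourier transform is $|\widehat{\chi_E}|^2$, so recovering $E$ from $N_E$ is the {\it phase retrieval problem} for a periodic crystal made of identical atoms. Translations and reflections do not change $N_E$. Patterson \cite{Pa} found many other pairs of sets with a common $2$-deck, and Rosenblatt \cite{Ro} described such pairs algebraically. That description does not tell how frequent they are.

\begin{problem}\label{prb:1}
Is almost every subset of $\Z/n\Z$ determined by its $2$-deck, up to translation and reflection, as $n\to\infty$?
\end{problem}

\begin{problem}\label{prb:2}
How many subsets of $\Z/n\Z$ can share one $2$-deck?
\end{problem}

A positive answer to Problem \ref{prb:1} is Conjecture 2 of Radcliffe and Scott \cite{RS}. Both problems are listed as open by Jaming and Kolountzakis \cite[Section 3.2]{JK}, the second one in terms of the cardinality of the sets. Elser \cite{El} conjectures the same uniqueness for {\it bit retrieval}, even in the presence of noise; {\it see} also \cite{BE}.

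For the $3$-deck, almost sure uniqueness holds because $\widehat{\chi_E}$ rarely vanishes \cite{RS,KK}. For the $2$-deck this is of no help. The known results include classifications for very small sets ({\it see} \cite{EJ}) and the bound $\frac12k^{k-2}$ for the number of inequivalent $k$-element sets with a given $2$-deck \cite{LSS}, which is void for dense sets. The closest result to ours is due to Kogler \cite{Ko}. He recently solved the analogue of Problem \ref{prb:1} for subsets of an interval of $\Z$, and deduced the Odlyzko--Poonen conjecture on random polynomials. His proof uses unique factorization in $\mathbb{F}_2[x]$, which leaves only $O(n2^n)$ pairs of sets whose autocorrelations agree modulo $2$. In $\Z/n\Z$ there are at least $2^{3n/2-1}$ such pairs, and we use a different method.

We answer Problem \ref{prb:1} positively, with no restriction on $n$ (Theorem \ref{th:main}). Outside a proportion $O(2^{-\sqrt n/3})$ of the sets, the only further ambiguity is the classical one between a set of cardinality $n/2$ and its complement. In particular, the number of distinct $2$-decks is asymptotic to $2^n/(2n)$. For Problem \ref{prb:2} we obtain the upper bound $\exp\bigl(n/(\log n)^{1-o(1)}\bigr)$, valid for every $2$-deck (Theorem \ref{th:count}).

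Let us outline the proof. If $E$ and $F$ have the same $2$-deck, then in each cyclotomic field the quotient of $\widehat{\chi_F}$, or of its conjugate, by $\widehat{\chi_E}$ is a number $u$ of modulus $1$ and of rather small height. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RSD1} shows that $u$ is almost determined by any one short multiple of $1\pm u$. The sum and the difference of the even parts of $\chi_E$ and $\chi_F$ provide such multiples. As even functions have only about $n/2$ coordinates, this bounds the entropy of $u$ from above. On the other hand, if many sets are exceptional, then the entropy of $u$ is large, except in the fields where $u$ is a root of unity. The two bounds turn out to be incompatible.

Section \ref{sec:reform} contains the statements, the case of two nearby sets, and the results we quote. Section \ref{sec:field} takes place in a single cyclotomic field and includes the proof of Theorem \ref{th:count}. The entropy estimates are in Section \ref{sec:entropy}, and Section \ref{sec:proof} completes the proof of Theorem \ref{th:main}. One computation with theta series is left to an appendix.

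\section{The $2$-deck problem on $\Z/n\Z$}\label{sec:reform}

\subsection{Reformulation and statement of the results}

We identify functions on $\Z/n\Z$ with vectors, write $\norm{f}$ for the Euclidean norm, and put
$$
f^*(j)=f(-j),\qquad \widehat f(k)=\sum_j f(j)e^{2\pi ijk/n}.
$$
A set $E$ is represented by $a=\chi_E-\frac12$, an element of $Q=\{\pm\frac12\}^n$. We call $a,b\in Q$ {\it partners} if $|\widehat a|=|\widehat b|$. The {\it symmetries} are the $4n$ maps generated by the translations, $a\mapsto a^*$ and $a\mapsto-a$. The images of $a$ under the symmetries are its {\it trivial} partners.

\begin{theorem}\label{th:main}
The proportion of $a\in Q$ that have a non-trivial partner is $O(2^{-\sqrt n/3})$. If $n$ is prime, it is $O(e^{-n/\log n})$.

Consequently, the proportion of subsets of $\Z/n\Z$ that are not determined by their $2$-deck up to translation and reflection is $O(2^{-\sqrt n/3})$ for odd $n$, and is
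$2^{-n}\binom{n}{n/2}+O(2^{-\sqrt n/3})$ for even $n$.
\end{theorem}

\begin{theorem}\label{th:count}
Every $a\in Q$ has at most $\exp\bigl(n/(\log n)^{1-o(1)}\bigr)$ partners.
\end{theorem}

The second part of Theorem \ref{th:main} follows from the first. Indeed, two sets have the same $2$-deck exactly when they are partners of equal cardinality. The complement of $E$ qualifies if and only if $|E|=n/2$, and it is a translate of $\pm E$ for at most $2n2^{n/2}$ sets $E$.

Call a partner of $a$ {\it far} if it differs in more than $n/100$ places from every trivial partner of $a$. A non-trivial partner that is not far is mapped by some symmetry to a partner $b\ne a$ that is close to $a$. So it is enough to prove the next two propositions.

\begin{proposition}\label{pr:near}
The proportion of $a\in Q$ with a partner $b\neq a$ that differs from $a$ in at most $n/100$ places is $O(2^{-\sqrt n/3})$. If $n$ is prime, it is $O(2^{-n/9})$.
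\end{proposition}

\begin{proposition}\label{pr:far}
For $n$ large, the proportion of $a\in Q$ with a far partner is at most $e^{-n/\log n}$.
\end{proposition}

\subsection{Partners at small distance}

\begin{proof}[Proof of Proposition \ref{pr:near}]
Let $s=a-b\in\{0,\pm1\}^n$, and let $q$ and $r$ be the sizes of the supports of $s$ and $\widehat s$. Then $q\le n/100$, and $qr\ge n$ by the uncertainty principle \cite{DS}.

Fix $s$. We have $a=s/2$ on the support of $s$. Moreover $2\re(\widehat a\,\overline{\widehat s})=|\widehat s|^2$, which confines $a$ to an affine subspace of codimension at least $r/2$. So the proportion of possible $a$ is at most $\min(2^{-q},2^{-r/2})\le2^{-q/2-r/4}$.

We now count the vectors $s$. By Galois conjugation, the vanishing of $\widehat s(k)$ depends only on the order of $k$. As $n$ has $n^{o(1)}$ divisors, there are $2^{n^{o(1)}}$ possible supports for $\widehat s$. Given this support, $s$ is determined by any $r$ consecutive values, and some $r$ consecutive values include at most $r/100$ non-zero ones. This leaves at most $n2^{r/8}$ choices for $s$. We conclude by summing over $q$ and the supports, since $q/2+r/8\ge\sqrt n/2$, and since $r\ge n-1$ when $n$ is prime.
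\end{proof}

\begin{remark}
The power $\sqrt n$ in Theorem \ref{th:main} cannot be replaced by a larger power of $n$. Let $n=m^2$. Suppose that $E$ contains the class $1\bmod m$, misses the class $-1\bmod m$, and meets any other two opposite classes in equally many points. This has probability $e^{-O(\sqrt n\log n)}$. Exchanging the full class with the empty one conjugates $\widehat{\chi_E}(k)$ when $m\mid k$ and does not change the other values. The resulting partner is trivial only if $E$ is within distance $2m$ of its image under a symmetry other than the identity, which is exponentially rare.
\end{remark}

\subsection{Notation and known results}

\begin{notation}
From now on $n$ is large, and
$$
L=\exp\bigl((\log\log n)^3\bigr),\qquad M=n^{1/100},\qquad \D=\{d:\ d\mid n,\ d\ge n/L\}.
$$
The letter $\eta$ stands for a positive quantity bounded by $(\log n)^{-1+o(1)}$, which may change at each occurrence. Thus $\eta\log L$ is again an $\eta$.

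For $d\mid n$ let $\zeta_d=e^{2\pi i/d}$ and $f[d]=\sum_jf(j)\zeta_d^j$. If $f\in\Z^n$, or if $f\in Q$ and $d>1$, then $f[d]\in\Z[\zeta_d]$, and its conjugates are the $\widehat f(k)$ with $k$ of order $d$. Let $V_d\subset\R^n$ be the space of functions whose Fourier transform is supported on the elements of order $d$. For a set $D$ of divisors, $\pi_D$ is the orthogonal projection onto $\bigoplus_{d\in D}V_d$, and
$$
\delta(D)=\frac1n\sum_{d\in D}\ffi(d).
$$
Finally $\theta(t)=\sum_{l\in\Z}e^{-tl^2}$, so that $\theta(t)=\sqrt{\pi/t}\;\theta(\pi^2/t)$.
\end{notation}

\noindent{\bf Fact 1.} {\sl A non-zero $f\in\Z^n$ with $f[d]=0$ for all $d\in D$ is not supported on $\delta(D)n$ consecutive points.}
\vskip3pt
This holds because $\delta(D)n$ is the degree of the product of the corresponding cyclotomic polynomials.
\vskip3pt
\noindent{\bf Fact 2.} {\sl We have $1-\delta(\D)\le(\log n)^{-3}$.}
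\vskip3pt
Indeed, with $s=1/\log\log n$ and $\ell$ running over primes,
$$
1-\delta(\D)\le\sum_{q\mid n,\ q>L}\frac1q\le L^{-s}\prod_{\ell\mid n}(1-\ell^{s-1})^{-1}\le L^{-s}(\log\log n)^{O(1)}.
$$
In the last step we replace the prime factors of $n$ by equally many of the smallest primes. These are $O(\log n)$ and so satisfy $\ell^s=O(1)$.

By Poisson summation, the sum of a centered Gaussian over a coset of a lattice is at most its sum over the lattice. Apart from this and the basic theory of cyclotomic fields \cite{Wa}, we rely on the following results. Here $\hgt$ is the absolute multiplicative Weil height.

\begin{enumerate}
\item[(A)] {\it The reverse Minkowski theorem} \cite[Theorem 1.2]{RSD1}. If every sublattice of a lattice $\Lambda$ of rank $m$ has determinant at least $1$, then $\sum_{x\in\Lambda}e^{-\pi t^2\norm{x}^2}\le3/2$ for $t=10(\log m+2)$.
\item[(B)] Among the non-zero sublattices of a lattice that minimize $\det^{1/\mathrm{rank}}$, there is one that contains all the others \cite{Gr}.
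\item[(C)] If $u\ne0$ lies in a cyclotomic field and is not a root of unity, then $\hgt(u)\ge5^{1/12}$ \cite{AD}.
\item[(D)] If $F$ is convex and $1$-Lipschitz on $\R^n$ and $a$ is uniform in $Q$, then $\P(|F(a)-\E F(a)|>t)\le Ce^{-ct^2}$, with absolute constants $C,c>0$ \cite{Ta}.
\end{enumerate}

\section{The results in one cyclotomic field}\label{sec:field}

In this section $d\in\D$, $K=\Q(\zeta_d)$ and $\ffi=\ffi(d)\ge n/L^2$. All estimates are uniform in $d$. We write $\sigma$ for the $\ffi$ embeddings of $K$ in $\C$, and $\Nm$ for the norm of a number or of an ideal. Recall that
\begin{equation}\label{eq:disc}
|\mathrm{disc}\,K|^{1/\ffi}=d\prod_{\ell\mid d}\ell^{-1/(\ell-1)}\gg d/\log n,
\end{equation}
and that for integers $y\neq0$ and $w$ of $K$, generating the ideal $(y,w)$,
\begin{equation}\label{eq:height}
\hgt(w/y)^\ffi=\frac{\prod_\sigma\max(|\sigma y|,|\sigma w|)}{\Nm(y,w)}.
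\end{equation}

\subsection{Short multiples}

\begin{lemma}\label{lm:RM}
(a) Let $\Lambda$ be a lattice of rank $\ffi$ and determinant $\Delta^\ffi$, with an isometry whose characteristic polynomial is the $d$-th cyclotomic polynomial. Then, with an absolute constant $C$,
$$
\sum_{x\in\Lambda}\exp\bigl(-C(\log n)^2\norm{x}^2/\Delta^2\bigr)\le3/2.
$$

(b) Let $\fa$ be a fractional ideal, let $r_\sigma=r_{\bar\sigma}>0$, and put $R^\ffi=\prod_\sigma r_\sigma/\Nm\fa$. At most $2\exp\bigl(O(R^2\log^3n)\bigr)$ elements $w\in\fa$ satisfy $\sum_\sigma|\sigma w|^2/r_\sigma^2\le\ffi$.
\end{lemma}

\begin{proof}
The sublattice given by (B) is invariant under the isometry. The cyclotomic polynomial is irreducible, so this sublattice has full rank and therefore equals $\Lambda$. Thus (A) applies to $\Lambda/\Delta$, which gives (a). For (b), give $\fa$ the squared norm $\sum|\sigma w|^2/r_\sigma^2$. Multiplication by $\zeta_d$ is an isometry, and $\Delta^2\gg d/(R^2\log n)$ by \eqref{eq:disc}.
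\end{proof}

Call an integer $w$ of $K$ {\it short} if $\sum_\sigma|\sigma w|^2\le\ffi nL^3$. By Parseval, $f[d]$ is short whenever $f\in\Z^n\cup Q$ and $\norm{f}^2\le nL$. Lemma \ref{lm:RM} (b) with $R^2\le nL^{-5}$ shows that
\begin{equation}\label{eq:few}
\text{an ideal of norm at least $L^{4\ffi}$ has at most $e^{\eta\ffi}$ short elements.}
\end{equation}

Call a prime ideal {\it small} if its norm is less than $M$, and {\it big} otherwise. There are at most $M^2$ small primes. Indeed, if $d=\ell^ed'$ with $\ell\nmid d'$, there are at most $d'$ primes above $\ell$, and their norm is at least $\max(\ell,d')$. We also put
$$
k_0=\lceil4\ffi\log L/\log M\rceil,
$$
so that $M^{k_0}\ge L^{4\ffi}$. Note that there are at most $e^{\eta\ffi}$ ways to choose up to $2k_0$ objects, with repetition, out of $O(\ffi\log n)$.

\begin{lemma}\label{lm:key}
Let $y\ne0$ be short. There are at most $e^{\eta\ffi}$ numbers $t\in K$ such that $\hgt(t)\le n^{0.3}$ and $ty$ is a short integer.
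\end{lemma}

\begin{proof}
Let $w=ty\ne0$. By \eqref{eq:height}, either $\Nm(y,w)\ge n^{0.1\ffi}$ or $\Nm w\le n^{0.4\ffi}$.

In the first case, $w$ belongs to an ideal $\fa$ that divides $y$, has norm at least $L^{4\ffi}$, and has at most $k_0$ big prime factors counted with multiplicity. As $\Nm y\le M^{51\ffi}$, the number $y$ has at most $51\ffi$ big prime factors. The exponents of the small primes in $\fa$ can be chosen in $n^{O(M^2)}$ ways. So there are at most $e^{\eta\ffi}$ such ideals $\fa$, and \eqref{eq:few} applies to each.

In the second case $\sum_\sigma\lfloor\log_M^+(\sqrt n/|\sigma w|)\rfloor\ge9\ffi$. We can therefore choose integers $e_\sigma=e_{\bar\sigma}\ge0$ of sum $2k_0$ such that $M^{e_\sigma}|\sigma w|\le\max(|\sigma w|,\sqrt n)$. There are at most $e^{\eta\ffi}$ choices of $(e_\sigma)$. For each of them, Lemma \ref{lm:RM} (b) with $\fa=(1)$ and $r_\sigma=(2nL^3)^{1/2}M^{-e_\sigma}$ leaves at most $e^{\eta\ffi}$ values of $w$.
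\end{proof}

\subsection{Labels and the number of partners}

Let $a,b$ be partners, $\alpha=a[d]$ and $\beta=b[d]$, so that $\alpha\bar\alpha=\beta\bar\beta$. A {\it label} of $(a,b)$ at $d$ is a number $u\in K$ with $u\bar u=1$, together with a valid equation
$$
u\alpha=\beta\quad\text{({\it direct} label)}\qquad\text{or}\qquad u\alpha=\bar\beta\quad\text{({\it reflected} label)},
$$
where $\hgt(u)$ is as small as possible among all such choices. These numbers are components of the spectral units of Rosenblatt \cite{Ro}. If $\alpha=0$, then $u$ is a root of unity. Otherwise $(\alpha,\beta)(\alpha,\bar\beta)\subset(\alpha)$, and \eqref{eq:height} gives
$$
\hgt(\beta/\alpha)\,\hgt(\bar\beta/\alpha)\le(\Nm\alpha)^{1/\ffi}\le(nL^3)^{1/2}.
$$
Hence every label satisfies
\begin{equation}\label{eq:label}
\hgt(u)\le n^{0.26}.
\end{equation}

A {\it labelled pair} is a pair of partners with a label $u_d$ at every $d\in\D$. We write $u_D=(u_d)_{d\in D}$. For $k$ of order $d$, we write $u(k)$ for the image of $u_d$ under $\zeta_d\mapsto e^{2\pi ik/n}$.

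\begin{proof}[Proof of Theorem \ref{th:count}]
Fix $a$. By \eqref{eq:label} and Lemma \ref{lm:key} with $y=a[d]$, there are at most $e^{\eta\ffi(d)}$ possible labels at $d$; this is also true when $a[d]=0$. The labels determine $\pi_\D b$. By Fact 2, $b$ then lies in an affine subspace of dimension at most $\eta n$, which contains at most $2^{\eta n}$ points of $Q$. So $a$ belongs to at most $e^{\eta n}$ labelled pairs.
\end{proof}

\subsection{Numbers of small height}

Let $u\in K$ with $u\bar u=1$, and let $\fb(u)$ be the ideal of those integers $w$ for which $uw$ is an integer. Then $(u)=\overline{\fb(u)}/\fb(u)$ and $\Nm\fb(u)=\hgt(u)^\ffi$. Let $\fb'(u)$ be the part of $\fb(u)$ that is prime to $n$.

\begin{lemma}\label{lm:small}
Let $u$ run over the elements of $K$ with $u\bar u=1$ and $\hgt(u)\le L^4$ that are not roots of unity. For fixed $s>1$,
$$
\sum_u\Nm\fb'(u)^{-s}\le e^{o(\ffi)},\qquad \sum_u\Nm\fb(u)^{-s}\le5^{-\ffi/48}e^{o(\ffi)}.
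$$
\end{lemma}

\begin{proof}
We have $\sum_\fp\Nm\fp^{-s}\le M^2+M^{(1-s)/2}\ffi\sum_\ell\ell^{-(s+1)/2}=o(\ffi)$, so the Dedekind zeta function satisfies $\zeta_K(s)=e^{o(\ffi)}$. The same holds for the real subfield $K^+$, in which at most $M^2$ primes have norm below $\sqrt M$.

By Kronecker's theorem, $\fb(u)$ determines $u$ up to a root of unity. The ideal $\fb(u)/\fb'(u)$ has at most $k_0$ big prime factors, taken among the $O(\ffi\log n)$ primes dividing $n$. So it has $e^{o(\ffi)}$ possible values, and the first bound follows.

By (C), the second bound follows from $\sum_u\Nm\fb(u)^{-3/4}\le e^{o(\ffi)}$. Since
$$
\prod_{j\bmod d}\Nm(1-\zeta_d^ju)=\Nm(1-u^d)\le2^\ffi,
$$
we may, at the cost of a factor $d$, sum only over those $u$ with $\Nm(1-u)\le2$. The integral ideal $\fd=(1-u)\fb(u)$ then satisfies
$$
\Nm\fd\le2\Nm\fb(u),\qquad \bar\fd=(1-\bar u)u\,\fb(u)=\fd.
$$
At most one prime ideal ramifies in $K/K^+$, so the sum of $\Nm\fd^{-3/4}$ over all integral ideals $\fd=\bar\fd$ is at most $2\zeta_{K^+}(3/2)=e^{o(\ffi)}$.

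It remains to see that each $\fd$ comes from $e^{o(\ffi)}$ numbers $u$. The number $t=1/(1-u)$ lies in $\fd^{-1}$ and has height at most $2L^4$. The integers $e_\sigma=\lfloor\log_M^+|\sigma t|\rfloor$ thus satisfy $\prod M^{e_\sigma}\le(2L^4)^\ffi$, so their sum is at most $2k_0$ and they can be chosen in $e^{o(\ffi)}$ ways. We conclude by Lemma \ref{lm:RM} (b) with $\fa=\fd^{-1}$ and $r_\sigma=M^{e_\sigma+1}$, for which $R\le M^2$.
\end{proof}

\section{Entropy estimates}\label{sec:entropy}

\subsection{Large families}

From now on $n$ runs through an infinite sequence, and we pass to subsequences without comment. A family $\Omega$ of labelled pairs is {\it large} if $|\Omega|\ge2^ne^{-\eta n}$. If a large family is split into at most $e^{\eta n}$ parts, then its biggest part is large. For instance, if a subset of $\D$ is attached to each pair, we may assume that it is the same for all pairs.

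We give $\Omega$ the uniform measure and write $H$ for Shannon entropy in bits. By the proof of Theorem \ref{th:count}, the random vectors $a$ and $b$ take each value with probability at most $2^{-n}e^{\eta n}$. In particular $H(a)=n-o(n)$.

\begin{lemma}\label{lm:typ}
Let $\Omega$ be large and, for each $n$, let $A$ be a complex $n\times n$ matrix of operator norm at most $1$. After removing a proportion $o(1)$ of $\Omega$, the following holds uniformly on $\Omega$, both for $c=a$ and for $c=b$. We have $\norm{Ac}^2=\frac14\mathrm{tr}(A^*A)+o(n)$, and for every bounded continuous $\Phi$ on $\C$, the average $\frac1n\sum_j\Phi((Ac)_j)$ is within $o(1)$ of its mean over $c\in Q$.
\end{lemma}

\begin{proof}
The function $\norm{Ac}$ is convex and $1$-Lipschitz. A smooth real $\Phi$ of compact support is a difference of two convex Lipschitz functions, and the corresponding averages are convex and $O(n^{-1/2})$-Lipschitz. By (D), a deviation by a fixed amount in $\norm{Ac}^2/n$ or in these averages is exponentially rare in $Q$, hence rare in $\Omega$. Apply a diagonal argument to countably many $\Phi$. The bound $\norm{Ac}^2\le n/4$ gives the tightness needed for general $\Phi$.
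\end{proof}

\subsection{A lower bound for the entropy of the labels}

Put $m(x)=\min(x,\frac12)$.

\begin{proposition}\label{pr:lower}
Let $\Omega$ be large and $D\subset\D$. Assume that no pair in $\Omega$ has a root of unity as its label at some $d\in D$. Then
$$
H(u_D)\ge n\,m(\delta(D))-o(n).
$$
\end{proposition}

The idea is that the labels force $a$ into a lattice. If they have little entropy, the probability of this event is about the inverse of the index, and Lemma \ref{lm:small} shows that these inverses have a small sum. Step 3 below compares $a$ with a sparser random vector, a device from the study of singular random matrices \cite{KKS,BVW}.

\begin{proof}
Otherwise there are fixed $h,\eps>0$ with $H(u_D)\le(h-\eps)n$ and $h+\eps\le m(\delta(D))$.

\smallskip
{\it Step 1: a regular family of labels.} For a pair in $\Omega$ and $D'\subset D$, let $p_{D'}$ be the proportion of pairs that have the same $u_{D'}$. By Markov's inequality, $p_D\ge2^{-hn}$ for a proportion at least $\eps$ of the pairs. For each of these choose $D_1\subset D$ that maximizes $2^{\delta(D_1)n}p_{D_1}$. Then $\delta(D_1)\ge\eps$ and $p_{D_1}\ge2^{-hn}$. For a proportion at least $e^{-\eta n}$ of $\Omega$, the set $D_1$ is the same and $p\le p_{D_1}<2p$, with one number $p\ge2^{-hn}$. Let $\F$ be the set of values of $u_{D_1}$ on these pairs. Then
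$$
e^{-\eta n}\le p|\F|\le1.
$$
For $D_0\subset D_1$, maximality gives $p_{D_1\setminus D_0}\le2p\,2^{\delta(D_0)n}$ on these pairs. Therefore
\begin{equation}\label{eq:fibre}
\text{at most $2\cdot2^{\min(h,\delta(D_0))n}$ members of $\F$ agree outside $D_0$.}
\end{equation}
For $u\in\F$ let
$$
\Lambda_u=\{f\in\Z^n:\ f[d]\in\fb(u_d)\text{ for all }d\in D_1\}.
$$
A pair with labels $u$ satisfies $a+\frac12\in\Lambda_u$. So, for a uniformly random set $E$,
\begin{equation}\label{eq:mass}
\P(\chi_E\in\Lambda_u)\ge pe^{-\eta n}.
\end{equation}

\smallskip
{\it Step 2: the lattices overlap little.} Let $f\in\Z^n$ be random, with independent coordinates and $\P(\norm f^2>nL)\le4^{-n}$. Assume that some $\lceil hn\rceil$ consecutive coordinates have no atom of mass above $\frac12$. We claim that
\begin{equation}\label{eq:overlap}
\sum_{u\in\F}\P(f\in\Lambda_u)\le e^{\eta n}.
\end{equation}
By Fact 1, the set $\{d\in D_1: f[d]=0\}$ equals a given $D_0$ with probability at most $2^{-\min(h,\delta(D_0))n}$. In that case, if $\norm f^2\le nL$ and $f\in\Lambda_u$, Lemma \ref{lm:key} leaves at most $e^{\eta\ffi(d)}$ values for $u_d$ at each $d\notin D_0$. Now use \eqref{eq:fibre} and sum over $D_0$ to get \eqref{eq:overlap}.

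We apply this to two kinds of vectors. For an interval $S$ of length $\lceil hn\rceil$, let $w_S$ be the difference of the indicators of two independent uniform subsets of $S$. Next, with $t_0=\log L$, let $g\in\Z^n$ have law proportional to $e^{-\pi^2\norm g^2/t_0}$; the atoms of its coordinates have mass at most $\sqrt{\pi/t_0}$. By Markov's inequality, at least half of the $u\in\F$ satisfy
\begin{equation}\label{eq:good}
\frac1n\sum_S\P(w_S\in\Lambda_u)+\P(g\in\Lambda_u)\le pe^{\eta n}.
\end{equation}
We keep only these $u$.

\smallskip
{\it Step 3: the dual lattice.} Let $\xi$ be uniform in the finite group $\Lambda_u^*/\Z^n$, and let $F(\xi)=\prod_j|\cos\pi\xi_j|$. Fourier inversion gives
$$
\P(\chi_E\in\Lambda_u)\le\E F,\qquad \P(w_S\in\Lambda_u)=\E\prod_{j\in S}\cos^2\pi\xi_j.
$$
By \eqref{eq:good} and the inequality between arithmetic and geometric means, $\E F^\kappa\le pe^{\eta n}$, where $\kappa=2\lceil hn\rceil/n\le1-\eps$. The points with $F<e^{-x}$ thus contribute at most $pe^{\eta n-\eps x}$ to $\E F$. Comparing with \eqref{eq:mass}, we get $\P(F\ge e^{-\eta n})\ge pe^{-\eta n}$. Also $F(\xi)\le e^{-\norm\xi^2}$ on $[-\frac12,\frac12]^n$.

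For a lattice $\Lambda\subset\Z^n$ of full rank, define
\begin{equation}\label{eq:Z}
Z_\Lambda(t)=\frac1{[\Z^n:\Lambda]}\sum_{\xi\in\Lambda^*}e^{-t\norm\xi^2}=\Bigl(\frac\pi t\Bigr)^{n/2}\sum_{f\in\Lambda}e^{-\pi^2\norm f^2/t},
\end{equation}
and write $Z=Z_{\Lambda_u}$. We have just shown that $Z(2t_0)\ge pe^{-\eta n}$. On the other hand, $Z(t_0)=\theta(t_0)^n\,\P(g\in\Lambda_u)\le pe^{\eta n}$.

Next, $Z(2t)^2\le Z(t)Z(4t)$, by the rotation argument of \cite{RSD2}: write $2\norm\xi^2+2\norm{\xi'}^2=\norm{\xi+\xi'}^2+\norm{\xi-\xi'}^2$ and note that, for fixed $\xi+\xi'$, the difference runs over a coset of $2\Lambda_u^*$. So each doubling of $t$, starting from $t_0$, divides $Z$ by at most $Z(t_0)/Z(2t_0)\le e^{\eta n}$. After $O(\log L)$ doublings we find
\begin{equation}\label{eq:Zlow}
Z(L^{12})\ge pe^{-\eta n}.
\end{equation}

\smallskip
{\it Step 4: removing the large heights.} Let $D_0=\{d\in D_1:\hgt(u_d)>L^4\}$. Step 3 gives $\P(g\in\Lambda_u)\ge2^{-n}$, while \eqref{eq:few} and Fact 1 give
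$$
\P(g\in\Lambda_u)\le4^{-n}+e^{\eta n}(\pi/t_0)^{\delta(D_0)n/2}.
$$
Hence $\delta(D_0)=o(1)$. Keep only the $u$ with the most frequent $D_0$, and put $D_2=D_1\setminus D_0$. By \eqref{eq:fibre}, the remaining $u$ have at least $p^{-1}e^{-o(n)}$ distinct restrictions to $D_2$.

\smallskip
{\it Step 5: the index.} Fix an integer $C$ with $\sum_\ell\ell^{-C}\le\eps/4$. The set of those $d$ for which $n/d$ is divisible by the $C$-th power of a prime has $\delta\le\eps/4$. Sort the other $d\in D_2$ by the number of prime factors of $n/d$, counted with multiplicity, modulo $C$. One of the classes, say $D_3$, has $\delta(D_3)\ge\eps/(2C)$. No ratio of two distinct members of $D_3$ is a prime power.

Let $\fc_d=\fb(u_d)$ for $d\in D_3$ and $\fc_d=\fb'(u_d)$ for $d\in D_2\setminus D_3$. Let $\Lambda\supset\Lambda_u$ be the lattice defined by $f[d]\in\fc_d$ for all $d\in D_2$. These conditions define pairwise coprime ideals of $\Z[x]/(x^n-1)$. Indeed, suppose that a maximal ideal of residue characteristic $\ell$ contains those attached to $d\ne d'$. Then $d/d'$ is a power of $\ell$, so $\ell\mid n$. As neither $\fc_d$ nor $\fc_{d'}$ is prime to $\ell$, both $d$ and $d'$ lie in $D_3$, which is impossible. So $[\Z^n:\Lambda]=\prod_{d\in D_2}\Nm\fc_d$.

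The lattice $\Lambda^*$ is contained in the orthogonal sum over $d\mid n$ of the lattices $(\Lambda\cap V_d)^*\subset V_d$. Each of these contains $(\Z^n\cap V_d)^*=\pi_{\{d\}}\Z^n$ with index at most $L^{4\ffi(d)}$. For $d\in\D$, its determinant is therefore at least $L^{-5\ffi(d)}$ by \eqref{eq:disc}, and Lemma \ref{lm:RM} (a) bounds the sum of $e^{-L^{12}\norm\xi^2}$ over it by $3/2$. For $d\notin\D$ it equals $\pi_{\{d\}}\Z^n\subset\frac1n\Z^n$, and the sum is at most $n^{O(\ffi(d))}$. By Fact 2,
$$
\sum_{\xi\in\Lambda^*}e^{-L^{12}\norm\xi^2}\le e^{o(n)}.
$$
Since $Z_\Lambda\ge Z$ by \eqref{eq:Z}, inequality \eqref{eq:Zlow} now gives $\prod_{d\in D_2}\Nm\fc_d\le p^{-1}e^{o(n)}$.

Finally, fix $s>1$ and sum $\prod\Nm\fc_d^{-s}$ over the restrictions found in Step 4. Lemma \ref{lm:small} yields
$$
p^{s-1}e^{-o(n)}\le5^{-\delta(D_3)n/48}e^{o(n)}.
$$
As $p\ge2^{-n}$, this is false when $s$ is close enough to $1$.
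\end{proof}

\subsection{Upper bounds}

For $\lambda,\omega>0$ put
$$
G_\lambda(\omega)=\omega\log_2\bigl(1+2\cdot2^{-\lambda/\omega}+2\cdot2^{-4\lambda/\omega}\bigr),\qquad G_\lambda(0)=0.
$$
This is the maximum of $\omega H(x)-\lambda\E x^2$ over all random $x\in\{0,\pm1,\pm2\}$. Hence $G_\lambda$ is increasing and convex. We call a subspace of $\R^n$ {\it spectral} if it is defined by requiring each $\widehat f(k)$ to lie in a prescribed real-linear subspace of $\C$. The even functions and the odd functions are examples.

\begin{lemma}\label{lm:sub}
Let $W$ be spectral, of dimension at most $(\omega+o(1))n$.

(a) A random $f\in W\cap\{0,\pm1,\pm2\}^n$ satisfies $H(f)\le\lambda\E\norm f^2+nG_\lambda(\omega)+o(n)$.

(b) Let $\mathcal C$ be a function on a large family such that $a-a'\in W$ for any two pairs $(a,b)$, $(a',b')$ with the same value of $\mathcal C$. Then $H(\mathcal C)\ge n-nG_1(\omega)-o(n)$.
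\end{lemma}

\begin{proof}
The orthogonal projection $P$ onto $W$ has the form $f\mapsto c_1*f+c_2*f^*$ with $\norm{c_2}\le1$. Its diagonal entries are $P_{jj}=c_1(0)+c_2(2j)$, so $\sum_j|P_{jj}-\frac1n\dim W|=O(\sqrt n)$. Take a matrix whose columns form an orthonormal basis of $W$, and choose a set $S$ of $\dim W$ rows with probability equal to the square of the corresponding minor. By the Cauchy--Binet formula this is a probability distribution, and $\P(j\in S)=P_{jj}$. The restriction of $f$ to $S$ determines $f$. Therefore
$$
H(f)\le\sum_jP_{jj}H(f(j))\le\omega\sum_jH(f(j))+o(n),
$$
which gives (a).

For (b), let $a'$ be a copy of $a$ that is conditionally independent of $a$ given $\mathcal C$, and let $w=a-a'$. The vector $w$ reveals $\norm w^2$ coordinates of $a$. So
$$
H(a\,|\,\mathcal C)\le H(w\,|\,a)=H(w)+H(a\,|\,w)-H(a)\le H(w)-\E\norm w^2+o(n).
$$
Now apply (a) with $\lambda=1$, and use $H(\mathcal C)\ge H(a)-H(a\,|\,\mathcal C)$.
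\end{proof}

In one case Lemma \ref{lm:sub} falls slightly short of what we need. We then use the fact that the Fourier coefficients of our vectors are not normally distributed. For an even function $y$ and $v\in\{1,\frac12\}$, put
$$
\Psi_v(y)=\frac1n\sum_k\psi\Bigl(\frac{\widehat y(k)}{\sqrt{vn}}\Bigr),\qquad\psi(z)=\frac{z^2}3-e^{-z^2}.
$$

\begin{lemma}\label{lm:theta}
Let $\kappa_1=1.1135$ and $\kappa_{1/2}=1.1221$. A random even $y\in\{0,\pm1,\pm2\}^n$ satisfies
$$
H(y)\le\frac n{2\log2}\Bigl(\E\Psi_v(y)+\tfrac12\log(\pi v)+\kappa_v+o(1)\Bigr).
$$
\end{lemma}

The proof is in the appendix.

\section{Far partners}\label{sec:proof}

We now prove Proposition \ref{pr:far}. If it fails, there is a large family $\Omega$ of labelled pairs of far partners. We may assume that the set
$$
T=\{d\in\D:\ u_d\text{ is a root of unity}\}
$$
is the same for all pairs, and that $\delta(T)\to\tau$. We are free to translate $a$ and to apply any symmetry to $b$. This multiplies the labels by roots of unity and may exchange their two types, but it preserves $T$ and keeps the pair far.

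\subsection{Two even functions}

Define
$$
X_\pm=(a+a^*)\pm(b+b^*).
$$
These are even functions with values in $\{0,\pm1,\pm2\}$, and $X_+\equiv X_-\pmod2$. With $\alpha=a[d]$ and $u=u_d$, of either type,
\begin{equation}\label{eq:X}
X_\pm[d]=2\re\bigl((1\pm u)\alpha\bigr)=(1\pm u)(\alpha\pm\overline{u\alpha}).
\end{equation}
\noindent{\bf Fact 3.} {\sl Each of $X_+$ and $X_-$ determines the labels up to $e^{\eta n}$ possibilities. If $u_d\ne\pm1$, then $u_d$, $X_+[d]$ and $X_-[d]$ determine $a[d]$.}
\vskip3pt
The second claim is clear from \eqref{eq:X}. For the first, if $X_\pm[d]\ne0$, apply Lemma \ref{lm:key} with $t=1/(1\pm u)$, whose height is at most $2n^{0.26}$. If $X_\pm[d]=0$, then $\mp b[d]\in\{\alpha,\bar\alpha\}$, so $u$ is a root of unity by the minimality of its height.

We say that $\Omega$ is {\it flat} if $\norm{X_+}$ and $\norm{X_-}$ are constant on $\Omega$, and if $H(X_+)$ and $H(X_-)$ change by only $o(n)$ on passing to any large subfamily. Every large family has a large flat subfamily: keep the pairs for which the two norms have given values and the two fibers of $X_\pm$ have sizes in given dyadic ranges.

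\begin{lemma}\label{lm:pair}
Let $\{X,Y\}=\{X_+,X_-\}$. There are a set $D\subset\D$, a large family $\Omega'\subset\Omega$ and a partition of $\Omega'$ into cells, with the following properties.
\begin{enumerate}
\item The function $Y$, the labels, and the $X[d]$ with $d\in\D\setminus D$ are constant on each cell. Each value of $Y$ is taken on at most $e^{o(n)}$ cells.
\item Pick a uniform pair in $\Omega'$, then a uniform pair in its cell, and let $X,X'$ be the corresponding functions. Then $y_1=\frac12(X+X')$ and $y_2=\frac12(X-X')$ have integer values, and on $\Omega'$
$$
H(X)-H(Y)+H(X,Y)+n\,m\bigl(\delta(D\setminus T)\bigr)\le H(y_1)+H(y_2)+o(n).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Call a set of pairs {\it regular} if on it each $X[d]$, $d\in\D$, is either constant or takes no value with frequency above $1/n$. By fixing frequent values one at a time, we find in any set of pairs a regular subset of relative size at least $n^{-|\D|}$. Removing such subsets repeatedly, we split each class of pairs with given $Y$ and given labels into $O(n^{|\D|+1})$ regular cells. Attach to each cell the set of those $d$ for which $X[d]$ is not constant. For a suitable $D$, the union $\Omega'$ of the cells attached to $D$ is large. Property (1) follows from Fact 3.

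The $y_i$ have integer values since $X\equiv Y\equiv X'\pmod 2$. By conditional independence and (1),
$$
H(y_1,y_2)=H(X,X')\ge H(X)+H(X\,|\,\text{cell})\ge H(X)+H(X\,|\,Y)-o(n).
$$
With probability $1-O(|\D|/n)$, we have $y_1[d]\neq0$ and $y_2[d]\ne0$ for all $d\in D$. By \eqref{eq:X}, $2y_i[d]$ is the product of $1\pm u_d$ and a short integer. Lemma \ref{lm:key} then gives $H(u_D\,|\,y_i)=o(n)$ for $i=1,2$. So the mutual information of $y_1$ and $y_2$ is at least $H(u_{D\setminus T})-o(n)$, and Proposition \ref{pr:lower} finishes the proof.
\end{proof}

\subsection{The case $\tau\le1/6$}

We first put the pairs in general position. Apply Lemma \ref{lm:typ} to the unitary Fourier matrix. By the central limit theorem, we may assume that the empirical distribution of the numbers $|\widehat a(k)|/\sqrt n$ tends to the law of $|\Gamma|$, where $\Gamma$ is a rotation invariant complex Gaussian with $\E|\Gamma|^2=\frac14$. The second moments converge too, by Parseval.

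Translate $a$ by $j$ and $b$ by $j'$, with $j,j'$ independent and uniform. This multiplies $\widehat a(k)$ by $e^{2\pi ijk/n}$ and $u(k)$ by $e^{2\pi i(\pm j'-j)k/n}$. Fix integers $(l,l')\ne(0,0)$ and a bounded continuous $\Phi$ that vanishes near $0$. In the sum
$$
\frac1n\sum_k\Phi\Bigl(\frac{|\widehat a(k)|}{\sqrt n}\Bigr)\Bigl(\frac{\widehat a(k)}{|\widehat a(k)|}\Bigr)^lu(k)^{l'},
$$
each term is multiplied by a character of $(j,j')$, and each character occurs a bounded number of times. So the sum has mean square $O(1/n)$. Here and below we ignore the $o(n)$ frequencies whose order is not in $\D$. Also, the probability that some $u_d$ becomes $\pm1$ is at most $2|\D|L/n=o(1)$.

We may therefore translate each pair so that no label is $\pm1$ and so that, uniformly on $\Omega$, the empirical distribution of $(\widehat a(k)/\sqrt n,u(k))$ tends to the law of $(\Gamma,e^{i\vartheta})$, with $\vartheta$ uniform and independent of $\Gamma$. The family remains large. Passing to a large subfamily, we assume that $u_T$ is constant and that $\Omega$ is flat.

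For either sign, put $z_k=\widehat{X_\pm}(k)/\sqrt n$ and $v_k=\frac12|1\pm u(k)|^2$. By \eqref{eq:X}, the empirical distribution of $(z_k,v_k)$ tends, with its second moments, to the law of $(x\sqrt V,V)$. Here $V=1+\cos\vartheta$ and $x$ is an independent standard normal variable. Hence
\begin{equation}\label{eq:profile}
\norm{X_\pm}^2=n+o(n),\qquad\Psi_1(X_\pm)=\tfrac13-\mu+o(1),
\end{equation}
where, in terms of the arithmetic-geometric mean,
$$
\mu=\E(1+2V)^{-1/2}=1/\mathrm{AGM}(1,\sqrt5)>0.6426.
$$

Name the two functions $X,Y$ in such a way that $H(X)\ge H(Y)$, and apply Lemma \ref{lm:pair}. Let $\delta(D\setminus T)\to\gamma$. By Facts 2 and 3 we have $H(X,Y)\ge n-o(n)$ on $\Omega'$, so
\begin{equation}\label{eq:gen}
\bigl(1+m(\gamma)\bigr)n\le H(y_1)+H(y_2)+o(n).
\end{equation}
We exclude three ranges of $\gamma$ in turn.

\smallskip
{\it The range $\gamma\ge\frac12$.} Let $z_k,z_k'$ correspond to $X,X'$. With $x$ standard normal,
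$$
\psi\Bigl(\frac{z_k+z'_k}{\sqrt2}\Bigr)+\psi\Bigl(\frac{z_k-z'_k}{\sqrt2}\Bigr)=\frac{z_k^2+z_k'^2}3-2\,\E_x\bigl[\cos(xz_k)\cos(xz'_k)\bigr].
$$
Given the cell, $z_k$ and $z_k'$ are independent with the same law, and $v_k$ is constant. Using $s^2\ge2st-t^2$, we get for each fixed $x$
$$
\E\bigl[\cos(xz_k)\cos(xz_k')\bigr]\ge\E\bigl[2e^{-v_kx^2/2}\cos(xz_k)-e^{-v_kx^2}\bigr].
$$
The average over $k$ of the right side tends to $\E e^{-Vx^2}$, whose mean over $x$ is $\mu$. Thus $\E\Psi_{1/2}(y_1)+\E\Psi_{1/2}(y_2)\le2(\frac13-\mu)+o(1)$. Lemma \ref{lm:theta} gives
$$
H(y_1)+H(y_2)\le\frac{\frac13-0.6426+\frac12\log\frac\pi2+1.1221+o(1)}{\log2}\,n\le1.499\,n,
$$
which contradicts \eqref{eq:gen}.

\smallskip
{\it The range $\frac1{18}\le\gamma\le\frac12$.} The vectors $y_1$ and $y_2$ are even, and $y_2[d]=0$ for $d\in\D\setminus D$. Apply Lemma \ref{lm:sub} (a) to both, with $\lambda=\frac13$. As $\norm{y_1}^2+\norm{y_2}^2=n+o(n)$, inequality \eqref{eq:gen} gives
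$$
1\le\tfrac13+G_{1/3}\bigl(\tfrac12\bigr)+G_{1/3}\bigl(\tfrac1{12}+\tfrac\gamma2\bigr)-\gamma.
$$
The right side is convex in $\gamma$. It is less than $1$ at both ends of the range, since
$$
G_{1/3}(\tfrac12)<0.683,\qquad G_{1/3}(\tfrac19)<0.036,\qquad G_{1/3}(\tfrac13)<0.363.
$$

\smallskip
{\it The range $\gamma\le\frac1{18}$.} Let $w=a-a'$ for two pairs in the same cell. By Fact 3, $w[d]=0$ for $d\in\D\setminus D$. For $k$ of order in $T$, the constancy of $Y$ gives $\re\bigl((1\pm u(k))\widehat w(k)\bigr)=0$, where $1\pm u(k)\ne0$ is the same throughout $\Omega'$. So $w$ lies in a fixed spectral subspace of dimension at most $(\tau/2+\gamma+o(1))n\le n/7$. Since $G_1(\frac17)<0.004$, Lemma \ref{lm:sub} (b) gives
$$
H(Y)\ge H(\text{cell})-o(n)\ge0.996\,n.
$$
But Lemma \ref{lm:theta} and \eqref{eq:profile} give
$$
H(Y)\le\frac{\frac13-0.6426+\frac12\log\pi+1.1135+o(1)}{2\log2}\,n\le0.994\,n.
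$$
This contradiction excludes $\tau\le1/6$.

\subsection{The case $\tau>1/6$}

This time we align $b$ with $a$. We may assume that the labels at all $d\in T$, with their types, are constant on $\Omega$.

\begin{lemma}\label{lm:align}
After applying one and the same symmetry to $b$ in all pairs, there is a set $T_0\subset T$ with $\delta(T_0)\to\tau$ such that $b[d]=a[d]$ for all $d\in T_0$ and all pairs in $\Omega$.
\end{lemma}

\begin{proof}
Write $\tau_n=\delta(T)$. We have $\pi_Tb=Ua$, where $Uf=c_1*f+c_2*f^*$. Here $\widehat{c_1}(k)=u(k)$ at the frequencies of order in $T$ with a direct label, $\widehat{c_2}(k)=\overline{u(k)}$ at those with a reflected label, and both vanish elsewhere. The entries $U_{jl}=c_1(j-l)+c_2(j+l)$ satisfy $|U_{jl}|\le\tau_n$ and $\sum_lU_{jl}^2\le1$. The diagonal entries of $\pi_T$ equal $\tau_n$.

Apply Lemma \ref{lm:typ} to $\pi_T$ and $U$, with $\Phi(z)=\cos(\pi z/\tau)$ for real $z$. Replacing $\tau$ by $\tau_n$ changes the averages by $o(1)$. For $\pi_T$ the mean over $Q$ is then $0$, because of the factor $\cos(\pi/2)$ that comes from the diagonal. Hence
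$$
\frac1n\sum_j\prod_l\cos\frac{\pi U_{jl}}{2\tau_n}=o(1).
$$
All factors are non-negative, so all but $o(n)$ rows of $U$ have an entry of modulus $\tau-o(1)$. For fixed $\eps>0$, only boundedly many $(j,l)$ satisfy both $|c_1(j-l)|\ge\eps$ and $|c_2(j+l)|\ge\eps$. Thus $c_1$ or $c_2$ has a value of modulus $\tau-o(1)$. After applying a symmetry to $b$, we get $c_1(0)=\tau-o(1)$.

Now $nc_1(0)$ is the sum of the traces of the direct labels $u_d$, $d\in T$. A root of unity other than $1$ in $\Q(\zeta_d)$ has trace at most $\ffi(d)/2$. So we can take for $T_0$ the set of $d\in T$ whose label is direct and equal to $1$.
\end{proof}

Put $r=1-\tau$ and $\pi'=\mathrm{Id}-\pi_{T_0}$. By Lemma \ref{lm:typ} we may assume that, for $c=a$ and $c=b$, up to errors $o(n)$,
$$
\norm{\pi'c}^2=\frac{rn}4,\qquad\norm{\pi'(c+c^*)}^2=\frac{rn}2,\qquad\norm{c+c^*}^2=\frac n2.
$$
We also assume that $\Omega$ is flat. Since $a-b=\pi'(a-b)$, the function $X_-$ lies in a spectral subspace of dimension $(r/2+o(1))n$, and
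\begin{equation}\label{eq:norms}
\norm{X_-}^2\le2rn+o(n),\qquad\norm{X_+}^2+\norm{X_-}^2=2n+o(n).
\end{equation}

\smallskip
{\it The value $r=0$.} Then $\norm{a-b}^2=o(n)$, which is impossible for far partners.

\smallskip
{\it The range $0<r\le\frac49$.} Use Proposition \ref{pr:lower}, Fact 3, and Lemma \ref{lm:sub} (a) with $\lambda=r/3$. Up to $o(n)$, we get
$$
rn\le H(u_{\D\setminus T})\le H(X_-)\le\Bigl(\frac{2r}3+G_{1/3}\bigl(\tfrac12\bigr)\Bigr)rn\le0.98\,rn,
$$
a contradiction.

\smallskip
{\it The range $\frac49\le r\le\frac56$.} If two pairs have the same $X_+$, $X_-$ and labels, then $a-a'$ is odd and, by Fact 3, vanishes at every $d\in\D\setminus T$. By Lemma \ref{lm:sub} (b) and Fact 3, on every large subfamily
$$
H(X_+,X_-)\ge n-nG_1(\tau/2)-o(n).
$$
Apply Lemma \ref{lm:pair} once with $X=X_+$ and once with $X=X_-$. Let $\gamma_+,\gamma_-\in[0,r]$ be the two limits of $\delta(D\setminus T)$. Lemma \ref{lm:sub} (a) applies to $y_1,y_2$ with $\omega=\frac12,\frac{\tau+\gamma_+}2$ in the first case, and with $\omega=\frac r2,\frac{\gamma_-}2$ in the second. Take $\lambda=\frac12$, write $G=G_{1/2}$, and add the two inequalities. By flatness, the terms $H(X)-H(Y)$ cancel. With \eqref{eq:norms} we obtain
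\begin{multline*}
1\le2G_1\bigl(\tfrac\tau2\bigr)+G\bigl(\tfrac12\bigr)+G\bigl(\tfrac r2\bigr)\\
+\Bigl[G\bigl(\tfrac{\tau+\gamma_+}2\bigr)-m(\gamma_+)\Bigr]+\Bigl[G\bigl(\tfrac{\gamma_-}2\bigr)-m(\gamma_-)\Bigr].
\end{multline*}
The brackets are convex in $\gamma_\pm$. The second one is at most $0$, since it vanishes at $0$ and is negative at $\frac56$. The first one is largest at $0$ or at $r$. Therefore
$$
1\le2G_1\bigl(\tfrac\tau2\bigr)+G\bigl(\tfrac12\bigr)+G\bigl(\tfrac{1-\tau}2\bigr)+\max\Bigl(G\bigl(\tfrac\tau2\bigr),\ G\bigl(\tfrac12\bigr)-m(1-\tau)\Bigr).
$$
The right side is convex in $\tau\in[\frac16,\frac59]$. We have $G(\frac12)<0.544$ and
\begin{gather*}
G_1(\tfrac1{12})<0.001,\qquad G(\tfrac5{12})<0.400,\qquad G(\tfrac1{12})<0.004,\\
G_1(\tfrac5{18})<0.062,\qquad G(\tfrac29)<0.114,\qquad G(\tfrac5{18})<0.186.
\end{gather*}
So the right side is less than $0.99$ at $\tau=\frac16$ and less than $0.97$ at $\tau=\frac59$. This last contradiction proves Proposition \ref{pr:far}, and with it Theorem \ref{th:main}. \qed

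\appendix

\section{A theta series estimate}

\begin{proof}[Proof of Lemma \ref{lm:theta}]
Let $\nu=\lfloor(n-1)/2\rfloor$ and
$$
\Theta=\sum_{y\in\Z^n,\ y=y^*}e^{-n\Psi_v(y)/2}.
$$
By Gibbs' inequality, it is enough to show that $\Theta\le e^{o(n)}\bigl(\sqrt{\pi v}\,e^{\kappa_v}\bigr)^\nu$.

With $z_k=\widehat y(k)/\sqrt{vn}$, expand
$$
\exp\Bigl(\sum_{k=1}^\nu e^{-z_k^2}\Bigr)=\sum_{l_1,\ldots,l_\nu\ge0}\ \prod_{k=1}^\nu\frac{e^{-l_kz_k^2}}{l_k!}.
$$
For fixed $y$, the terms are proportional to the law of independent Poisson variables of means at most $1$. So at least half of the sum comes from the tuples with $\max l_k\le\log n$ and $\sum l_k\le\nu+\nu^{2/3}$, and we keep only these. Put $q_{\pm k}=\frac13+l_k$ for $1\le k\le\nu$, and $q_k=\frac13$ if $2k=0$. The mean $\bar q$ of $q_1,\ldots,q_\nu$ is at most $\frac43+o(1)$, and
$$
\Theta\ll\sum_{(l_k)}\ \prod_k\frac1{l_k!}\ \sum_ye^{-B(y)/v},\qquad B(y)=\frac1{2n}\sum_{k\bmod n}q_k\,\widehat y(k)^2.
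$$

The lattice of even integer functions has the orthogonal basis $\chi_{\{j,-j\}}$, $0\le j\le n/2$. Apply the Gram--Schmidt process to this basis with respect to $B$, and let $g_j$ be the values of $B$ on the resulting vectors. Summing over one coordinate at a time, we get
$$
\sum_ye^{-B(y)/v}\le\prod_j\theta(g_j/v)=\prod_j\sqrt{\pi v/g_j}\ \theta(\pi^2v/g_j).
$$
Comparing determinants gives $\prod_jg_j\asymp\prod_{k=1}^\nu q_k$. For $1\le j\le\nu$,
$$
\frac13\le g_j\le B(\chi_{\{j,-j\}})=\frac1n\sum_kq_k+\frac1n\sum_kq_k\cos\frac{4\pi jk}n.
$$
By Parseval, the last term exceeds $n^{-1/4}$ for only $O(\sqrt n\log^2n)$ indices $j$. These indices, and those with $2j=0$, affect our estimates by a factor $e^{o(n)}$. For all the others $g_j\le\bar q+o(1)$, and we use the bound $\log\theta(t)\le2e^{-t}$, valid for $t\ge1$. Write
$$
w_l=\frac1{l!\sqrt{l+1/3}}.
$$

Let $v=1$. Then $2e^{-\pi^2/g_j}\le2e^{-3\pi^2/4}+o(1)<0.00123$. Moreover $\sum_lw_l=3.0409\ldots$, whose logarithm is less than $1.1122$. This gives the bound with $\kappa_1=1.1135$.

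Let $v=\frac12$. For $\frac13\le g\le\frac43$ we have
$$
2e^{-\pi^2/(2g)}\le10^{-6}+0.0131\log(3g)+\tfrac1{10}(g-1)^+.
$$
Indeed, the left side is convex, the right side is concave on $[\frac13,1]$ and on $[1,\frac43]$, and the inequality holds at $\frac13$, $1$ and $\frac43$. Summing over $j$, we find
$$
\prod_j\theta\Bigl(\frac{\pi^2}{2g_j}\Bigr)\le e^{10^{-6}\nu+o(n)}\bigl(1+e^{\nu(\bar q-1)/10}\bigr)\prod_{k=1}^\nu(3q_k)^{0.0131}.
$$
Therefore $\Theta\le e^{10^{-6}\nu+o(n)}(\pi/2)^{\nu/2}(S_0^\nu+S_1^\nu)$, where
\begin{align*}
S_0&=\sum_lw_l(3l+1)^{0.0131}=3.0689\ldots,\\
S_1&=\sum_lw_l(3l+1)^{0.0131}e^{(l-2/3)/10}=3.0704\ldots.
\end{align*}
In all three series, the terms with $l\ge9$ contribute less than $10^{-5}$. Since $\log3.071+10^{-6}<1.1221$, the proof is complete.
\end{proof}

\end{document}
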